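\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\DMT}{\mathsf{DMT}_{\mathrm{gm}}}
\newcommand{\MT}{\mathsf{MT}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\et}{\text{\rm\'et}}

\title{A motivic $t$-structure and a flat fundamental groupoid for integral Tate motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a bounded motivic $t$-structure on geometric Tate motives with integer
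coefficients, in the Nisnevich topology. The only hypothesis is the rational
Beilinson--Soul\'e vanishing conjecture for the base, so the result is unconditional over
$\Spec(\Z)$. With coefficients modulo a prime no hypothesis is needed. The heart has an exact
fibre functor to graded modules over a polynomial ring. Over a number field we show that
integral Tate motives form the bounded derived category of representations of an ordinary flat
affine groupoid. Spitzweck's derived fundamental group is the derived stabilizer of a point of
this groupoid.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we show that the abelian category of mixed Tate motives exists with integer
coefficients wherever it is known to exist with rational coefficients. (In characteristic $p$
we invert $p$.) We obtain it as the heart of a bounded $t$-structure on the triangulated
category whose morphisms are the integral motivic cohomology groups.

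With rational coefficients the picture is classical. If the base satisfies the
Beilinson--Soul\'e vanishing conjecture, then Levine \cite{Lev} defines a $t$-structure on Tate
motives by asking that the functor $\gr$ of weight graded pieces be $t$-exact. The heart is
Tannakian and defines the motivic fundamental group, see \cite{KM}, \cite{DG}.

With integer coefficients there is an obstruction. For a prime $\ell$ a power of the Bott
element gives a non-zero morphism
$$\theta\colon \Z/\ell\longrightarrow \Z/\ell(\ell-1).$$
The functor $\gr$ sends $\theta$ to zero. The Betti and \'etale realizations send it to an
isomorphism, although it is not one. So none of these functors can be a fibre functor on an
abelian heart.

Several substitutes have been found. Spitzweck \cite{Sp1}, \cite{Sp3} keeps $\gr$ and describes
integral Tate motives as representations of a \emph{derived} group scheme, without a
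$t$-structure. Positselski \cite{Pos1} works with exact categories, which for finite
coefficients consist of filtered Galois modules. In the \'etale topology $\theta$ becomes
invertible and there are integral abelian categories, see \cite{RT}, but the cohomology theory
changes. Cass, van den Hove and Scholbach \cite{CHS} use the $t$-structure generated by the
$\Z(n)$ on the large category of Tate motives. That $t$-structure exists for formal reasons, and
its truncations are given by infinite colimits.

Our first theorem says that these truncations preserve geometric motives and are computed by a
fibre functor. To our knowledge this is new for $\Spec(\Z)$ and for number fields. It is
asserted in \cite[\S4]{Hor} that Levine's definition can be used verbatim with integer
coefficients. By proposition (\ref{nogo}) one half of that definition has to be changed.
Voevodsky's counterexample \cite[Proposition 4.3.8]{Voe1} to an integral motivic $t$-structure
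uses a conic without rational points, and does not concern Tate motives.

Let us describe the method. Tate motives are the modules over an Adams graded
$E_\infty$-algebra $A$, and $\gr$ is base change along the augmentation $A\to\Z$. We replace
this base point by a line,
$$\rho\colon A\longrightarrow R=\Z[\tau],$$
which modulo $\ell$ is restriction to an algebraic closure of the function field. Base change
along $\rho$ turns $\theta$ into multiplication by $\tau^{\ell-1}$, which is neither zero nor
invertible. The main point is that tensoring with $R\otimes_AR$ over $R$ is \emph{left exact}.
Rationally this follows from the vanishing conjecture. Modulo $\ell$ it only requires motivic
cohomology in degrees $\le1$, which is known. The standard $t$-structure on $R$-modules then
descends along $\rho$, and it preserves perfect objects because $R$ is regular.

In general $R\otimes_AR$ can have cohomology in positive degrees. Its vanishing is the integral
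form of the $K(\pi,1)$-conjecture. We prove this vanishing for global fields, including the prime
$2$ in the presence of real places. For these fields all derived structure therefore disappears.

The parameter $\tau$ is suggested by the filtered modules of \cite{Pos1} and \cite{Gal}. Descent
along $\rho$ is analogous to the even filtration of ring spectra \cite{HRW}, \cite{Pst}. The
arithmetic argument in section (\ref{global}) adapts the cup product criterion and the use of
auxiliary primes of Labute and Schmidt \cite{Lab}, \cite{Sch}. Koszulity of the Milnor ring of
a global field modulo $\ell$ was proved by Positselski \cite{Pos2}.

We do not prove new cases of the Beilinson--Soul\'e conjecture, and we do not prove the
$K(\pi,1)$-conjecture for arbitrary fields.

\section{Statement of the main results}

Let $X$ be a connected scheme which is smooth and of finite type over a field or over a ring of
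$S$-integers in a number field. Let $K$ be its function field and $e$ the exponential
characteristic of $K$. The coefficient ring $\Lambda$ is either $\Z[1/e]$, or $\F_\ell$ for a
prime $\ell\nmid e$. In characteristic zero the first case is $\Lambda=\Z$. We write
$\DMT(X)_\Lambda$ for the triangulated category of motives generated by the $\Lambda(n)$,
$n\in\Z$. We set $R=\Lambda[\tau]$, graded with $\tau$ in degree $1$.

We call $(X,\Lambda)$ \emph{admissible} if $\Lambda=\F_\ell$, or if $\Lambda=\Z[1/e]$ and
\begin{equation}\tag{BS}
H^i(X,\Q(n))=0\quad\text{for } i\le 0<n .
\end{equation}
Condition (BS) holds for finite fields, global fields and their rings of $S$-integers, by
theorems of Quillen, Borel and Harder.

\begin{theorem}\label{thm1}
Let $(X,\Lambda)$ be admissible. Then $\DMT(X)_\Lambda$ has a bounded $t$-structure with the
following properties.
\begin{enumerate}
\item An object lies in degrees $\le0$ if and only if it is an iterated extension of objects
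$\Lambda(n)[i]$ with $i\ge0$. An object $M$ lies in degrees $\ge0$ if and only if
$\Hom(\Lambda(n),M[i])=0$ for all $n$ and all $i<0$.
\item There is a conservative $t$-exact tensor functor $\omega$ to the bounded derived category
of finitely generated graded $R$-modules.
\item The heart $\MT(X)_\Lambda$ is a noetherian abelian category with a right exact tensor
product. It contains all $\Lambda(n)$.
\item For $\Lambda=\Z[1/e]$ the functor to $\DMT(X)_\Q$ is $t$-exact for Levine's
$t$-structure.
\end{enumerate}
\end{theorem}

A $t$-structure with all $\Z[1/e](n)$ in its heart forces the vanishing in (BS) for $i<0$. So
the hypothesis is necessary except possibly in degree $0$.

Let $A$ be the graded motivic algebra of $X$ and put $B^1=\Lambda\otimes_A\Lambda$. This is the
coordinate ring of the Adams graded derived group scheme of \cite{Sp1}. We say that
$(X,\Lambda)$ is a $K(\pi,1)$ if $H^i(B^1)=0$ for $i>0$.

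\begin{theorem}\label{thm2}
Let $(X,\Lambda)$ be admissible. There is a flat commutative graded Hopf algebroid
$(R,\Gamma)$ with the following properties.
\begin{enumerate}
\item The functor $\omega$ identifies the category of iterated extensions of the $\Lambda(n)$
with the category of graded $\Gamma$-comodules which are finitely generated and projective
over $R$.
\item If $(X,\Lambda)$ is a $K(\pi,1)$, then $\omega$ identifies $\MT(X)_\Lambda$ with the
category $\mathrm{comod}(\Gamma)$ of all graded comodules which are finitely generated over
$R$, and
$$\DMT(X)_\Lambda\simeq\D^b(\mathrm{comod}(\Gamma)),\qquad
B^1\simeq\Lambda\otimes^{\mathbf L}_R\Gamma\otimes^{\mathbf L}_R\Lambda .$$
\end{enumerate}
\end{theorem}

Both theorems are proved in section (\ref{tstructure}).

\begin{theorem}\label{thm3}
Let $K$ be a global field. Then $(\Spec(K),\Lambda)$ is a $K(\pi,1)$. In particular, for a
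number field $K$ the category $\DMT(K)_\Z$ is the bounded derived category of finitely generated
graded comodules over a flat Hopf algebroid over $\Z[\tau]$, and
$$H^i(K,\Z(n))=\Ext^i_{\MT(K)_\Z}(\Z(0),\Z(n))\quad\text{for all } i,n .$$
\end{theorem}

The proof occupies section (\ref{global}). Further cases are treated in section
(\ref{examples}).

\section{Preliminaries and notation}

We use stable $\infty$-categories \cite{HA} and cohomological indexing. From now on all tensor
products are derived. Complexes carry an Adams grading, and $M_n$ is the part of $M$ in Adams
degree $n$. Our sign for this grading is opposite to the one in \cite{Sp1}.

We write $M\ge0$, resp.\ $M\le0$, if the underlying complex of $M$ has no cohomology in
negative, resp.\ positive, degrees. If both hold we call $M$ \emph{discrete}. For a graded
$E_\infty$-algebra $B$ we let $\D_a(B)$ be the category of $B$-modules which vanish in Adams
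degrees $<a$. It is closed under limits and colimits.

Motives are modules over Spitzweck's motivic cohomology spectrum \cite{Sp3}. We use the
following known facts.

\begin{enumerate}
\item[(F1)] There is a graded $E_\infty$-$\Lambda$-algebra $A=A(X)$, functorial in $X$, with
$A_n=R\Gamma(X,\Lambda(n))$, and there is a tensor equivalence $\DMT(X)_\Lambda\simeq\Perf(A)$.
The motive $M$ corresponds to the module with components $R\Gamma(X,M(n))$. We have $A_n=0$
for $n<0$ and $A_0=\Lambda$. See \cite{Sp2}, \cite{Sp3}.

\item[(F2)] Let $F$ be a field. If $m$ is invertible in $F$, then $H^i(F,\Z/m(n))$ is
$H^i_\et(F,\mu_m^{\otimes n})$ for $i\le n$ and zero for $i>n$, compatibly with products
\cite{Voe2}. The comparison for $i\le n$ also holds on $X$ if $m$ is invertible there
\cite{Gei}. If $F$ has characteristic $p$, then $H^i(F,\Z/p(n))=0$ for $i\neq n$ \cite{GL}.

\item[(F3)] There is a coniveau spectral sequence \cite{Gei}
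$$E_1^{p,q}=\bigoplus_{x\in X^{(p)}}H^{q-p}(k(x),\Z/m(n-p))\Longrightarrow H^{p+q}(X,\Z/m(n)).$$
By (F2) the terms with $p\ge1$ lie in total degrees $\ge2$. Hence restriction from $X$ to $K$
is bijective on $H^i(-,\Z/m(n))$ for $i\le0$ and injective for $i=1$.

\item[(F4)] If $X$ is the spectrum of a ring of $S$-integers in a global field, with $S$
finite, then each $A_n$ is a perfect complex of $\Lambda$-modules. This rests on Quillen's
finiteness theorems and (F2), see \cite{Kah}.
\end{enumerate}

\section{Connected algebras and descent}

A graded $E_\infty$-$\Lambda$-algebra $B$ is \emph{connected} if $B_n=0$ for $n<0$ and
$B_0=\Lambda$. These are the algebras of Tate type of \cite{Sp1}. Let $B_+$ be the augmentation
ideal and put $\gr M=M\otimes_B\Lambda$.

For modules $M,N$ which are bounded below in Adams degree, the bar construction filters
$M\otimes_BN$ with quotients
\begin{equation}\label{bar}
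M\otimes_\Lambda(B_+[1])^{\otimes s}\otimes_\Lambda N,\qquad s\ge0 .
\end{equation}
This filtration is finite in each Adams degree.

\begin{lemma}\label{weights}
Let $B$ be connected and $M\in\D_a(B)$. Then $M$ is the colimit of a sequence
$0=W_{a-1}\to W_a\to W_{a+1}\to\cdots$ with $W_n/W_{n-1}\simeq B\otimes_\Lambda(\gr M)_n$. In
particular $\gr$ is conservative on $\D_a(B)$, and $M$ is perfect if $\gr M$ is a perfect graded
complex.
\end{lemma}

\begin{proof}
For $N\in\D_n(B)$ the map $N_n\to(\gr N)_n$ is an equivalence by (\ref{bar}). The cone $N'$ of
$B\otimes_\Lambda N_n\to N$ lies in $\D_{n+1}(B)$, and $\gr N'$ is obtained from $\gr N$ by
deleting Adams degree $n$. Starting from $M$ we get maps $M\to M^{(n)}$ with
$M^{(n)}\in\D_n(B)$. Let $W_n$ be the fibre of $M\to M^{(n+1)}$.
\end{proof}

\begin{lemma}\label{descent}
Let $B\to B'$ be a map of connected algebras. Then
$$\D_a(B)\longrightarrow\Tot\,\D_a\big(B'^{\otimes_B(\bullet+1)}\big)$$
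is an equivalence.
\end{lemma}

\begin{proof}
We apply the descent form of the Barr--Beck theorem \cite[\S4.7.5]{HA}. Its base change
condition holds for any pushout of $E_\infty$-algebras. The functor $-\otimes_BB'$ is
conservative because $\gr$ factors through it. It remains to show that
\begin{equation}\label{tot}
\Tot(N^\bullet)\otimes_BB'\longrightarrow\Tot(N^\bullet\otimes_BB')
\end{equation}
is an equivalence when $N^\bullet$ is a cosimplicial object of $\D_a(B)$ such that
$N^\bullet\otimes_BB'$ is split.

Let $I$ be the fibre of $B\to B'$ and let $L_k$ be the cone of $I^{\otimes_Bk}\to B$. Then $L_k$
is an iterated extension of the modules $B'\otimes_BI^{\otimes_Bj}$ with $j<k$. So
$N^\bullet\otimes_BL_k$ is an iterated extension of split cosimplicial objects, and (\ref{tot})
is an equivalence for it. Now $I\in\D_1(B)$, so the fibre of
$N^\bullet\to N^\bullet\otimes_BL_k$ lies in $\D_{a+k}(B)$. Both $\Tot$ and $-\otimes_BB'$
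preserve this bound. Hence (\ref{tot}) is an equivalence in Adams degrees $<a+k$, for every $k$.
\end{proof}

We call an $R$-module $N$ \emph{coflat} if $M\otimes_RN\ge0$ for every $R$-module $M\ge0$.

\begin{lemma}\label{coflat}
Let $N\in\D_a(R)$. Suppose that $\kappa\otimes_RN\ge0$ for every residue field $\kappa$ of
$\Lambda$, where $\tau$ acts on $\kappa$ by zero. Then $N$ is coflat, and $H^0(N)$ is a flat
$R$-module.
\end{lemma}

\begin{proof}
The condition $M\otimes_RN\ge0$ is stable under extensions and filtered colimits in $M$. So we
may assume that $M$ is discrete and finitely generated. Filter $M$ by Adams degree. Only finitely
many quotients contribute to a given Adams degree of $M\otimes_RN$. Thus we may assume that $M$
is a cyclic $\Lambda$-module killed by $\tau$. The torsion case follows from the hypothesis. The
case $M=\Lambda=\Z[1/e]$ follows from the triangle $(\Q/\Lambda)[-1]\to\Lambda\to\Q$. So $N$ is
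coflat, and in particular $N\ge0$.

Let $N'$ be the cone of $H^0(N)\to N$. It lies in degrees $\ge1$, and $R$ has global dimension
at most $2$. So $M\otimes_RN'[-1]\ge0$ for discrete $M$. It follows that
$M\otimes_RH^0(N)\ge0$, which says that $H^0(N)$ is flat.
\end{proof}

\section{The base point}

In this section and the next $(X,\Lambda)$ is admissible. Fix an algebraic closure
$\overline K$ of $K$, and a generator $\tau$ of $\varprojlim\mu_m(\overline K)$, where $m$ is
prime to $e$. By (F2) the motivic algebra of $\overline K$ with coefficients in $\Z/m$ is the
discrete algebra $(\Z/m)[\tau]$.

\begin{lemma}\label{point}
There is a map of graded $E_\infty$-$\Lambda$-algebras $\rho\colon A\to R$ which modulo each
prime $\ell\nmid e$ is restriction to $\overline K$, and such that $\rho\otimes\Q$ factors
through the augmentation.
\end{lemma}

\begin{proof}
For $\Lambda=\F_\ell$ we take the restriction map. Let $\Lambda=\Z[1/e]$, and let
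$\widehat R=\varprojlim_m(\Z/m)[\tau]$, the limit being taken in each Adams degree. Restriction
to $\overline K$ gives a map $A\to\widehat R$. The algebra $R$ is the homotopy pullback of
$$\widehat R\longrightarrow\widehat R_\Q\longleftarrow R_\Q .$$
So it suffices to show that the induced map $A_\Q\to\widehat R_\Q$ is homotopic to the composite
$A_\Q\to\Q\to R_\Q\to\widehat R_\Q$.

By (BS) the algebra $A_\Q$ is cohomologically connected. It therefore has a minimal model whose
generators have positive cohomological degree \cite[Part IV]{KM}. A map from this model to a
discrete algebra kills all generators. Hence any two maps $A_\Q\to\widehat R_\Q$ are homotopic.
\end{proof}

We fix such a $\rho$ and put
$$C=R\otimes_AR,\qquad P=\Lambda\otimes_AR .$$
Thus $P=\Lambda\otimes_RC$ and $B^1=P\otimes_R\Lambda$.

Let $\F_\ell$ be a residue field of $\Lambda$. Put $A_\ell=A\otimes_\Lambda\F_\ell$ and
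$d=[K(\mu_\ell):K]$. By (F2) and (F3) we have $A_\ell\ge0$ and $H^0(A_\ell)=\F_\ell[\theta]$,
where $\theta$ restricts to $\tau^d$ over $\overline K$. So $\F_\ell[\theta]$ is the connective
cover of $A_\ell$, and $\F_\ell[\theta]\to A_\ell$ is a map of $E_\infty$-algebras. We obtain a
connected $\F_\ell$-algebra
$$\overline A=A_\ell\otimes_{\F_\ell[\theta]}\F_\ell .$$

\begin{lemma}\label{reduction}
The ideal $\overline A_+$ lies in cohomological degrees $\ge1$. The complex
$P\otimes_\Lambda\F_\ell$ is an iterated extension of $d$ Adams shifts of
$\F_\ell\otimes_{\overline A}\F_\ell$.
\end{lemma}

\begin{proof}
The complex $\overline A$ is the cone of multiplication by $\theta$. For the first claim we must
show that $\theta$ acts injectively on $H^1(A_\ell)$. This group vanishes in Adams degree $0$.
In Adams degree $n\ge1$ it embeds into $H^1_\et(K,\mu_\ell^{\otimes n})$ by (F2) and (F3). There
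$\theta$ acts through an isomorphism $\mu_\ell^{\otimes n}\cong\mu_\ell^{\otimes(n+d)}$ of Galois
modules.

For the second claim we write
$$P\otimes_\Lambda\F_\ell\simeq
\F_\ell\otimes_{\overline A}\big(\overline A\otimes_{A_\ell}\F_\ell[\tau]\big)
\simeq\F_\ell\otimes_{\overline A}\F_\ell[\tau]/(\tau^d)$$
and filter the $\overline A$-module $\F_\ell[\tau]/(\tau^d)$ by Adams degree.
\end{proof}

\begin{proposition}\label{key}
The algebra $C$ is coflat for both of its $R$-module structures.
\end{proposition}

\begin{proof}
By symmetry and lemma (\ref{coflat}) we need $P\otimes_\Lambda\kappa\ge0$ for each residue field
$\kappa$ of $\Lambda$. For $\kappa=\F_\ell$ this follows from lemma (\ref{reduction}) and the
filtration (\ref{bar}) over $\F_\ell$. For $\kappa=\Q$ lemma (\ref{point}) gives
\begin{equation}\label{rational}
P_\Q\simeq(\Q\otimes_{A_\Q}\Q)\otimes_\Q\Q[\tau],
\end{equation}
and the claim follows from (BS) and (\ref{bar}) over $\Q$.
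\end{proof}

\section{The $t$-structure and the groupoid}\label{tstructure}

For an $A$-module $M$ we put $\omega M=M\otimes_AR$. Note that
$\gr M=\omega M\otimes_R\Lambda$.

\begin{proposition}\label{big}
The category $\D_a(A)$ has a $t$-structure for which the conservative functor
$\omega\colon\D_a(A)\to\D_a(R)$ is $t$-exact.
\end{proposition}

\begin{proof}
Let $R^k=R^{\otimes_A(k+1)}$. Give $\D_a(R^k)$ the $t$-structure whose non-positive part is
generated, under colimits and extensions, by the free modules on one generator of Adams degree
$\ge a$ \cite[Proposition 1.4.4.11]{HA}. Its non-negative part consists of the modules $N\ge0$.
For $k=0$ this is the standard $t$-structure.

Base change along a coface map $R^k\to R^{k+1}$ preserves the generators, so it is right
$t$-exact. On underlying complexes it sends $N$ to $N\otimes_AR\simeq N\otimes_RC$, where $R$
acts on $N$ through any of the tensor factors of $R^k$. By proposition (\ref{key}) it is also
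left $t$-exact.

The totalization in lemma (\ref{descent}) can be computed over the subcategory of injective maps
in $\Delta$. So $\D_a(A)$ is a limit of categories with $t$-structures along $t$-exact functors.
Truncating level by level gives a $t$-structure on this limit.
\end{proof}

An object lies in either half of this $t$-structure if and only if its image under $\omega$
does. In particular the $t$-structures for different $a$ are compatible.

\begin{proof}[Proof of theorem (\ref{thm1})]
Let $M$ be a perfect $A$-module. It lies in some $\D_a(A)$. Let $M'$ be a truncation of $M$.
Then $\omega M'$ is a truncation of the perfect $R$-module $\omega M$. It is perfect because $R$
is regular noetherian. Hence $\gr M'$ is perfect, and so is $M'$ by lemma (\ref{weights}). Thus
the $t$-structure restricts to $\Perf(A)$. It is bounded because $\omega$ is conservative. This
proves (2).

On the heart, $\omega$ is an exact faithful functor to a noetherian category, so the heart is
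noetherian. The tensor product is right $t$-exact because this is true over $R$. The module
$\omega\Lambda(n)$ is free of rank one. This proves (3).

Suppose that $\omega M\le0$. Then $\gr M\le0$, so each $(\gr M)_n$ is represented by a bounded
complex of finite free $\Lambda$-modules in degrees $\le0$. By lemma (\ref{weights}), $M$ is an
iterated extension of objects $\Lambda(n)[i]$ with $i\ge0$. The converse is clear, and the
description of the other half follows by orthogonality. This proves (1). It also shows that the
$t$-structure does not depend on $\rho$.

Finally $(\omega M)_\Q\simeq(\gr M)_\Q\otimes_\Q\Q[\tau]$ by lemma (\ref{point}). Levine's
$t$-structure is the one for which $\gr$ is $t$-exact, so (4) follows.
\end{proof}

\begin{proof}[Proof of theorem (\ref{thm2})]
Put $\Gamma=H^0(C)$. By proposition (\ref{key}) and lemma (\ref{coflat}) it is flat over $R$ on
both sides. If $N\ge0$ and $H^0(N)$ is flat, then coflatness of $C$ gives
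$$H^0(N\otimes_RC)=H^0(H^0(N)\otimes_RC)=H^0(N)\otimes_R\Gamma .$$
By induction $H^0(R^k)=\Gamma^{\otimes_Rk}$. So the cosimplicial ring $H^0(R^\bullet)$, together
with the symmetry of $C$, makes $(R,\Gamma)$ a flat Hopf algebroid.

Let $\mathcal H$ be the heart of $\D_a(A)$. The functor $\omega$ from $\mathcal H$ to the
discrete modules in $\D_a(R)$ is exact and conservative. It has a right adjoint, given by
restriction along $\rho$ followed by truncation. By Beck's theorem $\mathcal H$ is the category
of coalgebras for the comonad
$$G(N)=H^0(N\otimes_RC).$$
If $N$ is flat, then $G(N)=N\otimes_R\Gamma$ is again flat. So a $G$-coalgebra structure on a flat
module is the same as a $\Gamma$-comodule structure. By lemma (\ref{weights}), $\omega M$ is
finitely generated and projective if and only if $M$ is an iterated extension of objects
$\Lambda(n)$. This proves (1).

Now suppose that $B^1\le0$. Applying lemma (\ref{weights}) twice over $R$ gives $P\le0$ and then
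$C\le0$. Hence $C=\Gamma$, which gives the formula for $B^1$. Moreover
$G(N)=N\otimes_R\Gamma$ for all $N$, so $\mathcal H$ is the category of all comodules in Adams
degrees $\ge a$. By lemma (\ref{weights}) the perfect objects among them are the finitely
generated ones.

It remains to show that the realization functor $\D^b(\MT(X)_\Lambda)\to\DMT(X)_\Lambda$ is an
equivalence. By \cite[3.1.16]{BBD} it suffices to show that any morphism $f\colon M\to N[i]$,
with $M,N\in\MT(X)_\Lambda$ and $i>0$, is killed by a monomorphism $N\to N'$ in
$\MT(X)_\Lambda$.

Choose $a$ with $M,N\in\D_a(A)$. Embed $\omega N$ into an injective graded $R$-module, and let
$J$ be the part of this module in Adams degrees $\ge a$. The module $\omega M$ has a free
resolution with generators in Adams degrees $\ge a$. Therefore
$$\Hom_A(M,J[i])=\Ext^i_R(\omega M,J)=0 .$$
As an $A$-module $J$ lies in $\mathcal H$, since $\omega J=J\otimes_R\Gamma$ is discrete. The
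adjoint map $N\to J$ is a monomorphism, since the composite $\omega N\to\omega J\to J$ is one.
It kills $f$.

Every comodule $L$ is the filtered union of its finitely generated subcomodules. Indeed, for a
finitely generated submodule $L'\subset L$, the preimage of $L'\otimes_R\Gamma$ under the
coaction is a subcomodule contained in $L'$, and these preimages exhaust $L$. Apply this to
$\omega J$. Since $M$ is compact, $f$ is already killed in a finitely generated subobject $N'$
of $J$ containing $N$.
\end{proof}

The next statement shows that the change of base point was needed.

\begin{proposition}\label{nogo}
There is no $t$-structure on $\DMT(X)_\Lambda$ for which $\gr$ is $t$-exact.
\end{proposition}

\begin{proof}
Suppose there is one, and let $\F_\ell$ be a residue field of $\Lambda$. Since $\gr$ is
conservative, the objects $\F_\ell(n)$ lie in the heart, and $\gr$ is faithful on the heart. But
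$\theta\colon\F_\ell(0)\to\F_\ell(d)$ is non-zero, while $\gr(\theta)=0$ for degree reasons.
\end{proof}

\section{Global fields}\label{global}

Let $K$ be a global field and $\ell\nmid e$ a prime. It is not enough to prove the $K(\pi,1)$
property of $K$ rationally and modulo each $\ell$, since this would leave room for divisible
torsion in $H^1(B^1)$. We therefore prove it modulo $\ell$ for a cofinal family of rings of
$S$-integers, where (F4) applies.

Put $E=K(\mu_\ell)$ and $d=[E:K]$, and identify $\mu_\ell$ with $\F_\ell$ over $E$. Real places
of $E$ occur only if $\ell=2$, and then $E=K$. We refer to \cite{NSW} for the class field theory
which we use.

\begin{lemma}\label{prime}
Let $S'$ be a finite set of finite places of $K$ containing those above $\ell$, and let
$a_v\in K_v^*/\ell$ be given for $v\in S'$. Then there are a finite place $q\notin S'$, with only
one place of $E$ above it, and a class $y\in K^*/\ell$ with the following properties: $y_v=a_v$
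for $v\in S'$, the class $y$ is trivial at the real places, and $v(y)\equiv0\pmod\ell$ for all
finite $v\notin S'\cup\{q\}$.
\end{lemma}

\begin{proof}
Let $L$ be the maximal abelian extension of $K$ of exponent $\ell$ which is unramified at the
finite places outside $S'$. It is finite. Its Galois group is the quotient of the id\`eles by
$K^*$, the $\ell$-th powers, and the units at the finite places outside $S'$. Let $a$ be an
id\`ele with components $a_v$ on $S'$ and $1$ elsewhere.

The degrees of $L$ and $E$ are coprime. By Chebotarev's theorem there is a place $q$ whose
Frobenius generates $\mathrm{Gal}(E/K)$ and is inverse to the class of $a$ in
$\mathrm{Gal}(L/K)$. If $\pi_q$ is a uniformizer, then $a\pi_q$ agrees with some $y\in K^*$ up
to $\ell$-th powers and such units.
\end{proof}

Let $S_0$ be any non-empty finite set of finite places of $K$. Enlarge it so that it contains
the places above $\ell$ and so that the $S_0$-units take all possible signs at the real places.
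Let $V_0\subset E^*/\ell$ be the finite group of classes which are unramified at all finite
places not above $S_0$.

By Chebotarev's theorem we can choose finite sets $T$ and $T'$ of finite places, split in $E$ and
disjoint from $S_0$ and from each other, with the following property:
\begin{equation}\label{detect}
\text{a class in $V_0$ which is locally trivial above $T$, or above $T'$, is zero.}
\end{equation}
For $v\in S_0$ choose a non-trivial class $a_v\in K_v^*/\ell$. If $\ell=2$ we take the class
which defines the unramified quadratic extension, so that the Hilbert symbol $(a_v,a_v)$ is
trivial. For $v\in T\cup T'$ choose a non-trivial unit class $u_v$. All these classes stay
non-trivial over $E$, because $d$ is prime to $\ell$.

Two applications of lemma (\ref{prime}) give first $(y,q)$ and then $(y',q')$, with the
following prescribed local components:
$$\begin{array}{c|cccc}
 & v\in S_0 & v\in T & v\in T' & v=q\\ \hline
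y & a_v & 1 & u_v & \\
y' & a_v & u_v & 1 & 1
\end{array}$$
Put $S=S_0\cup T\cup T'\cup\{q,q'\}$ and $X=\Spec(\mathcal O_{K,S})$. Let $X_E$ be the
normalization of $X$ in $E$, and let $\Sigma$ be the set of places of $E$ above $S$. We write
$$V=H^1_\et(X_E,\F_\ell),\qquad Y=\langle y,y'\rangle\subset V .$$
Let $V_+\subset V$ and $W\subset H^2_\et(X_E,\F_\ell)$ be the subspaces of classes which vanish
at the real places of $E$. Then $Y\subset V_+$.

By (\ref{detect}) and class field theory we have $\Pic(X_E)/\ell=0$, and hence $\Pic(X)/\ell=0$.
So the local invariants identify $W$ with the space of vectors in $\F_\ell^\Sigma$ with sum
zero.

\begin{lemma}\label{cup}
We have $Y\cdot Y=0$ and $Y\cdot V_+=W$.
\end{lemma}

\begin{proof}
By the table, the local invariants of $y\cdot y$ vanish away from the place above $q$. Those of
$y\cdot y'$ and $y'\cdot y'$ vanish away from the place above $q'$. The invariants add up to
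zero, so all three products vanish.

Let $\lambda\in\F_\ell^\Sigma$ be a linear form which annihilates $Y\cdot V_+$. We must show that
$\lambda$ is constant. The linear form
$$x\longmapsto\sum_{w\in\Sigma}\mathrm{inv}_w(\lambda_wy\cdot x)$$
on $V$ vanishes on $V_+$, so it is a combination of signs at real places. Thus the family
$(\lambda_wy_w)_{w\in\Sigma}$, completed by suitable classes at the real places, is orthogonal
to $V$. By Poitou--Tate duality the image of $V$ in the sum of the local groups is its own
orthogonal complement. Hence there is $\chi\in V$ with $\chi_w=\lambda_wy_w$ for all
$w\in\Sigma$.

The class $\chi-\lambda_qy$ is locally trivial above $T$ and $q$, and unramified above $T'$ and
$q'$. So it lies in $V_0$, and it vanishes by (\ref{detect}). It follows that
$\lambda_w=\lambda_q$ wherever $y_w$ is non-trivial, in particular above $S_0\cup T'$.

The same argument for $y'$, with $T$ and $T'$ exchanged, gives $\lambda_w=\lambda_{q'}$ above
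$S_0\cup T$. Since $S_0$ is not empty, $\lambda$ is constant.
\end{proof}

\begin{proposition}\label{koszul}
For this $X$ the complex $\F_\ell\otimes_{\overline A}\F_\ell$ is discrete.
\end{proposition}

\begin{proof}
We first compute $H=H^*(\overline A)$. By (F2) and (F3), $H^i(X,\F_\ell(n))$ is \'etale
cohomology for $i\le n$ and vanishes for $i>n+1$. For $i=n+1$ it is the cokernel of the residue
map
$$K^M_n(K)/\ell\longrightarrow\bigoplus_{v\notin S}K^M_{n-1}(k(v))/\ell .$$
This cokernel is $\Pic(X)/\ell=0$ for $n=1$. For $n=2$ it is $SK_1(\mathcal O_{K,S})/\ell$,
which vanishes by \cite{BMS}. For the other $n$ the target is zero. Hence $\theta$ acts
injectively on $H^*(A_\ell)$, and
$$H^i=\bigoplus_{i\le n<i+d}H^i_\et(X,\mu_\ell^{\otimes n})\cong H^i_\et(X_E,\F_\ell).$$
The classes $y$ and $y'$ have Adams degree $1$. So under this isomorphism multiplication by them
is the cup product on $X_E$, and lemma (\ref{cup}) holds in $H$.

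We claim that $H$ is Koszul for the cohomological grading. Write $V_+=Y\oplus U$. If $E$ has $r$
real places, choose $\epsilon_1,\dots,\epsilon_r\in V$ such that $\epsilon_j$ is negative exactly
at the $j$-th one. Then $H^2$ is the direct sum of $W$ and the span of the $\epsilon_j^2$. For
$i\ge3$ restriction identifies $H^i$ with the sum of the cohomology groups at the real places,
so the $\epsilon_j^i$ form a basis. In particular $H$ is generated by $V$.

Filter $H$ multiplicatively by giving $Y$, $U$ and the $\epsilon_j$ the filtration degrees $0$,
$1$ and $2$. We have $Y\cdot Y=0$ and $Y\cdot U=W$. Every other product of two generators lies
in $W$, except for the $\epsilon_j^2$. So the associated graded algebra is the fibre product over
$\F_\ell$ of the polynomial rings $\F_\ell[\epsilon_j]$ and of the algebra
$$H'=\F_\ell\oplus(Y\oplus U)\oplus W,\qquad Y\cdot Y=U\cdot U=0,\quad Y\cdot U=W .$$

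Order a basis of $Y\oplus U$ so that the basis of $Y$ comes first. The lexicographically first
monomials which form a basis of $W$ all begin in $Y$ and end in $U$. No two of them overlap in a
word of length three. So $H'$ is quadratic and has a Poincar\'e--Birkhoff--Witt basis, and it is
therefore Koszul \cite[Chapter 4]{PP}. Koszulity passes to fibre products over the ground field,
and from an associated graded algebra to the filtered algebra \cite{PP}. This proves the claim.

In the spectral sequence of the filtration (\ref{bar}), the part of
$\mathrm{Tor}^H_s(\F_\ell,\F_\ell)$ of cohomological degree $t$ contributes to
$H^{t-s}(\F_\ell\otimes_{\overline A}\F_\ell)$. By the claim only $t=s$ occurs.
\end{proof}

\begin{proof}[Proof of theorem (\ref{thm3})]
Let $\F_\ell$ be a residue field of $\Lambda$, and let $X$ be as above. By proposition
(\ref{koszul}) and lemma (\ref{reduction}) the complex $P(X)\otimes_\Lambda\F_\ell$ is discrete.
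Since $B^1$ is the cone of $\tau$ on $P$, we get $B^1(X)\otimes_\Lambda\F_\ell\le0$.

By (F4) and (\ref{bar}) each $B^1(X)_n$ is a perfect complex. Nakayama's lemma therefore gives
$H^i(B^1(X))_{(\ell)}=0$ for $i>0$.

The set $S_0$ was arbitrary, so $B^1(K)$ is the filtered colimit of such $B^1(X)$. Hence
$H^i(B^1(K))_{(\ell)}=0$ for $i>0$. This holds for every $\ell$, so $B^1(K)\le0$. The remaining
assertions follow from theorem (\ref{thm2}).
\end{proof}

\section{Examples}\label{examples}

\subsection{The integers}

Theorem (\ref{thm1}) gives an abelian category $\MT(\Z)_\Z$ with an exact tensor functor to the
rational category of \cite{DG}. As for any heart,
$$\Ext^1(\Z(0),\Z(n))=H^1(\Spec(\Z),\Z(n)),$$
and $\Ext^2$ injects into $H^2$. For instance $\Ext^1(\Z(0),\Z(2))$ is cyclic of order $24$.

The morphism $\theta$ of the introduction is now a monomorphism:
$$0\longrightarrow\Z/\ell\overset{\theta}{\longrightarrow}\Z/\ell(\ell-1)\longrightarrow
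Q_\ell\longrightarrow0 .$$
Up to an Adams shift, $\omega Q_\ell=\F_\ell[\tau]/(\tau^{\ell-1})$. So $Q_\ell$ is a non-zero
mixed Tate motive whose \'etale realization vanishes. We do not claim that $\Spec(\Z)$ is a
$K(\pi,1)$.

\subsection{Finite fields}

Let $K=\F_q$ and $\Lambda=\Z[1/p]$. The computation of $B^1$ in this case is left open in
\cite{Sp1}.

\begin{proposition}
The pair $(\Spec(\F_q),\Lambda)$ is a $K(\pi,1)$. The algebra $P\subset\Q[\tau]$ has the
$\Lambda$-basis
$$b_n=\frac{\tau^n}{(q-1)(q^2-1)\cdots(q^n-1)},\qquad n\ge0 .$$
The algebra $B^1$ is discrete. It equals $\Lambda\oplus\bigoplus_{n\ge1}\Z/(q^n-1)\cdot b_n$,
and its product is given by Gaussian binomial coefficients,
$b_ib_j=\binom{i+j}{i}_qb_{i+j}$.
\end{proposition}

\begin{proof}
We have $A_n\simeq\Z/(q^n-1)[-1]$ for $n\ge1$. So $B^1\le0$ by (\ref{bar}), and
$P=\Lambda\otimes_R\Gamma$ is a flat $\Lambda$-module. Each $P_n$ is finitely generated by
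(\ref{bar}), and $P_\Q=\Q[\tau]$ by (\ref{rational}). Hence $P_n$ is free of rank one, and
$B^1_n=P_n/\tau P_{n-1}$ is a finite cyclic group for $n\ge1$.

Its order is the multiplicative Euler characteristic of the bar complex in Adams degree $n$. A
derived tensor product of two or more finite groups has Euler characteristic $1$. So only the
term $A_n[1]$ contributes, and the order is $q^n-1$. The formula for $b_n$ follows by induction,
and it determines the product.
\end{proof}

\subsection{Punctured lines and moduli spaces}

Let $X'$ be the complement of $r$ disjoint sections in $\mathbf A^1_X$. If $(X,\Lambda)$ is
admissible, then so is $(X',\Lambda)$, by the localization triangle.

The same triangle shows that the algebra $N=\Lambda\otimes_{A(X)}A(X')$ has
$N_+\simeq\Lambda^r[-1]$. Since $B^1(X')\simeq B^1(X)\otimes_N\Lambda$, the filtration
(\ref{bar}) shows that $X'$ is a $K(\pi,1)$ if $X$ is one.

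Thus theorem (\ref{thm1}) applies to $\mathbf P^1\setminus\{0,1,\infty\}$ and to all the moduli
spaces $M_{0,n}$ over $\Z$. Over a global or finite field both parts of theorem (\ref{thm2})
apply to them.

\subsection{Finite coefficients}

For $\Lambda=\F_\ell$ theorem (\ref{thm1}) holds for every field $K$ of characteristic different
from $\ell$. Suppose that $\mu_\ell\subset K$. Then $H^*(\overline A)$ is the Milnor ring
$K^M_*(K)/\ell$, with equal Adams and cohomological degrees. Lemma (\ref{reduction}) gives
$$H^i(P)_n=\mathrm{Tor}^{K^M_*(K)/\ell}_{n-i,\,n}(\F_\ell,\F_\ell).$$
So $K$ is a $K(\pi,1)$ exactly when its Milnor ring is Koszul, in agreement with \cite{Pos1}.
Positselski's Koszulity conjecture thus says that the groupoid $R^\bullet$ is an ordinary one.
The $t$-structure and its fibre functor exist independently of that conjecture.

\end{document}
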